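\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\Kdim}{Kdim}
\DeclareMathOperator{\repdim}{rep.dim}
\newcommand{\HH}{\mathrm{HH}}
\newcommand{\HB}{\overline{\mathrm{HH}}}
\newcommand{\Dsg}{D_{\mathrm{sg}}}
\newcommand{\T}{\mathcal T}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
\newcommand{\lev}[2]{\langle #1\rangle_{#2}}

\begin{document}

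\title{The Krull dimension of Hochschild cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Hochschild cohomology ring of every finite dimensional algebra has finite Krull dimension, smaller than the Loewy length. Modulo nilpotent elements it is finitely generated if the algebra is representation-finite or, more generally, syzygy-finite.
\end{abstract}

\maketitle

\section{Introduction}

Our aim is to prove a finiteness theorem for the Hochschild cohomology ring that holds for all finite dimensional algebras.

Let $A$ be a finite dimensional algebra over an algebraically closed field $k$. Write $\HB(A)$ for the quotient of $\HH^*(A)$ by the ideal generated by its homogeneous nilpotent elements. This is a reduced commutative graded algebra, and the support varieties of $A$-modules are closed subsets of its spectrum, see~\cite{SS}.

For an incidence algebra, $\HH^*(A)$ is the cohomology of a finite simplicial complex~\cite{C,GS}, so $\HB(A)$ vanishes in positive degrees. In~\cite{Re} Redondo constructs classes in $\HH^*(A)$, for a much larger family of algebras, from a poset $\Sigma$ attached to a presentation of $A$. In positive degrees her cocycles take values in the radical, so they are nilpotent. Thus $\HB(A)$ is a part of Hochschild cohomology that this comparison does not reach, and one would like to know how large it can be.

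In~\cite{SS} Snashall and Solberg conjectured that $\HB(A)$ is always finitely generated. This was proved for self-injective representation-finite algebras in~\cite{GSS1} and for monomial algebras in~\cite{GSS2}. Xu~\cite{X} found a counterexample, which Snashall~\cite{Sn} extended to all characteristics, and Wang and Zhou~\cite{WZ} recently gave a symmetric one. To our knowledge no weaker form of the conjecture has been established in general. For instance, it was not known whether $\HH^*(A)$ can contain a polynomial ring in infinitely many variables.

In~\cite{BIKO} Bergh, Iyengar, Krause and Oppermann bound the Krull dimension of $\HB(A)$ by the Loewy length and by the representation dimension. They assume that $\Ext^*_A(A/\rad A,A/\rad A)$ is a noetherian module over $\HH^*(A)$. Under the same assumption, a self-injective algebra for which this dimension is at least three is wild~\cite{BS,F}. The assumption forces $A$ to be Gorenstein~\cite{EHSST}, and it already makes the dimension finite. A result with no such assumption is known in commutative algebra and rational homotopy, where it concerns the radical of the homotopy Lie algebra~\cite{FHJLT}.

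We prove that \emph{every} finite dimensional algebra $A$, of Loewy length $\ell(A)$, satisfies
\[ \Kdim \HB(A)\ \le\ \trdeg \HB(A)\ \le\ \ell(A)-1, \]
see Theorem~\ref{main}. The bound is sharp. For the presentations considered in~\cite{Re}, it shows that $\Kdim\HB(A)$ is at most the dimension of the simplicial complex of $\Sigma$. We also bound $\Kdim\HB(A)$ by $\repdim A-1$, and by $2$ if $A$ is tame. It follows that the cohomology rings of all finite categories, finite dimensional Hopf algebras and finite tensor categories have finite Krull dimension, see Corollary~\ref{tensor}. For tensor categories this is a consequence of the finite generation conjecture of Etingof and Ostrik~\cite{EO}, which we do not assume. Finally, we prove the conjecture of Snashall and Solberg for all syzygy-finite algebras, see Theorem~\ref{fg}. This class contains all representation-finite algebras and all monomial algebras. We do not know whether $\HB(A)$ has finitely many minimal primes for arbitrary $A$.

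The bounds come from Theorem~\ref{centre}, on the graded centre of a triangulated category. Its proof uses Koszul objects and the ghost lemma as in~\cite{ABIM,BIKO,KLS,O,Ro}. That method needs a regular sequence, which in~\cite{BIKO} is supplied by the noetherian hypothesis. We obtain one by enlarging the field and localizing at a generic point, where the relevant module becomes free whatever its size. The idea of detecting transcendence degree homologically after a field extension goes back to Resco's work on division algebras~\cite{Res}.

Section 2 collects the notation and the standard facts we need. Section 3 associates Koszul objects to a family of central elements, and Section 4 introduces generic points. The main results are proved in Section 5, and Section 6 contains examples.

\section{Preliminaries}

\subsection{Algebras and extension of scalars}\label{algebras}

Modules are finitely generated right modules. We put $S=A/\rad A$, and $\ell(A)$ is the least $\ell$ with $\rad^\ell A=0$. We write $\add M$ for the class of direct summands of finite sums of copies of $M$, and $\Omega X$ for the syzygy of $X$.

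Suppose that $A$ is not semisimple. Its \emph{representation dimension} $\repdim A$ is the least global dimension of an algebra $\End_A(M)$, where $M$ is a generator and cogenerator. If this algebra has global dimension $m$, then $m\ge2$ and every module has a resolution of length at most $m-2$ by modules in $\add M$, see~\cite{Au}.

The algebra $A$ is \emph{syzygy-finite} if there are an integer $n$ and a module $M$ such that $\Omega^nX\in\add M$ for all modules $X$. Representation-finite algebras have this property with $n=0$, and monomial algebras with $n=2$, see~\cite{Z}. The algebra is \emph{tame} if for each $d$ there are finitely many $k[x]$-$A$-bimodules $M_i$, free of finite rank over $k[x]$, such that every indecomposable module of dimension $d$ is isomorphic to some $M_i/(x-\lambda)M_i$ with $\lambda\in k$.

For a field extension $K$ of $k$ we write $A_K=A\otimes_kK$ and $X_K=X\otimes_kK$. As $k$ is algebraically closed, $\rad A_K=(\rad A)_K$. Hence extension of scalars preserves the Loewy length and the global dimension.

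\begin{lemma}\label{transfer}
Let $K$ be an algebraically closed extension of $k$.
\begin{itemize}
\item[(a)] If $A$ is syzygy-finite, so is $A_K$.
\item[(b)] If $A$ is tame, every indecomposable $A_K$-module has the form $Y'\otimes_{k(\lambda)}K$ for some $\lambda\in K$ and some $A_{k(\lambda)}$-module $Y'$.
\end{itemize}
\end{lemma}

\begin{proof}
The theory of algebraically closed fields is model complete. So a first order sentence with parameters in $k$ that holds in $k$ also holds in $K$. Fix $d$, and regard a module of dimension $d$ as a tuple of matrices.

(a) Let $n$ and $M$ be as in the definition. Replace $X$ by the kernel of $X\otimes_kA\to X$, and do this $n$ times. The result has dimension $e=d(\dim A-1)^n$, and it is the sum of $\Omega^nX$ and a projective module. Hence it is a direct summand of $(M\oplus A)^e$. That this holds for all $X$ of dimension $d$ is a first order sentence. So all $n$-th syzygies over $A_K$ lie in $\add(M\oplus A)_K$.

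(b) Once the bimodules $M_i$ are fixed, the condition in the definition of tameness is a first order sentence.
\end{proof}

\subsection{Transcendence degree}

For a commutative algebra $R$ over a field, $\trdeg R$ is the supremum of the sizes of its finite algebraically independent subsets. The Krull dimension satisfies $\Kdim R\le\trdeg R$, whether or not $R$ is finitely generated~\cite[Theorem 5.5]{Ke}.

\begin{lemma}\label{homogeneous}
Let $R$ be a commutative $\mathbb Z$-graded algebra with $\trdeg R\ge r\ge1$. Then $R$ contains $r$ algebraically independent homogeneous elements, all of the same even degree.
\end{lemma}

\begin{proof}
Any $r$ independent elements lie in a subalgebra $R'$ generated by finitely many homogeneous elements. Choose a prime $\q$ of $R'$ that meets the polynomial ring on these $r$ elements in zero. The domain $R'/\q$ has transcendence degree at least $r$. So some $r$ of the homogeneous generators, say $w_1,\dots,w_r$, are independent. After squaring them, we may assume that their degrees $d_i$ are even.

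If all the $d_i$ are zero we are done. Otherwise, say $d_1\ne0$, let $\varepsilon$ be its sign and take $a>\max|d_i|$. The elements $w_1^a$ and $w_i^{|d_1|}w_1^{a-\varepsilon d_i}$, for $i\geq2$, have degree $ad_1$. They are independent because their exponent matrix is non-singular.
\end{proof}

\subsection{Graded centres and generation}\label{generation}

Let $\T$ be an essentially small triangulated category, linear over a field $K$. Put $\Hom^*(X,Y)=\bigoplus_j\Hom(X,Y[j])$ and $\End^*(X)=\Hom^*(X,X)$. For $d$ even, let $Z^d(\T)$ be the space of natural transformations $z:\mathrm{id}\to[d]$ that commute with the shift. The sum $Z^{\ev}(\T)$ of these spaces is a commutative graded $K$-algebra, the even part of the \emph{graded centre}. It acts on each $\Hom^*(X,Y)$, and composition is bilinear for this action. We say that $z$ \emph{vanishes on} $X$ if $z_X=0$, and that it is \emph{nilpotent on} $X$ if some power of $z$ vanishes on $X$.

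Given an object $G$, let $\lev G0=0$, and let $\lev G1$ consist of the direct summands of finite sums of shifts of $G$. Let $\lev G{n+1}$ consist of the direct summands of the objects $X$ that fit in a triangle $U\to X\to V\to U[1]$ with $U\in\lev Gn$ and $V\in\lev G1$. An extension of an object of $\lev Ga$ by an object of $\lev Gb$ lies in $\lev G{a+b}$. The \emph{Rouquier dimension} $\dim\T$ is the least $n\geq 0$ such that $\T=\lev G{n+1}$ for some $G$, see~\cite{Ro}. The next statement is the well-known ghost lemma.

\begin{lemma}\label{ghost}
Let $H_0\to H_1\to\dots\to H_n$ be natural transformations between contravariant cohomological functors on $\T$. If each of them is zero on all shifts of $G$, then their composite is zero on $\lev Gn$.
\end{lemma}

\begin{proof}
The cases $n\le1$ are clear. Take a triangle $U\to X\to V\to U[1]$ with $U\in\lev G{n-1}$ and $V\in\lev G1$. By induction, the image in $H_{n-1}(X)$ of an element of $H_0(X)$ restricts to zero on $U$. So it comes from $H_{n-1}(V)$, and therefore it maps to zero in $H_n(X)$.
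\end{proof}

Take $H_i=\Hom(-,X[id])$ and $z\in Z^d(\T)$. The lemma shows that if $z$ vanishes on $G$, then $z^n$ vanishes on every $X\in\lev Gn$. In particular, the objects on which $z$ is nilpotent form a thick subcategory.

\subsection{Hochschild cohomology and the singularity category}\label{singularity}

The \emph{singularity category} $\Dsg(A)$ is the quotient of the bounded derived category $D^b(A)$ by the perfect complexes. Each of its objects is isomorphic to a shift of a module, and $X\cong(\Omega X)[1]$ for every module $X$. For modules $X$ and $Y$ over a finite dimensional algebra over any field,
\[ \Hom_{\Dsg(A)}(X,Y[j])=\varinjlim_i\ \underline{\Hom}_A(\Omega^{i+j}X,\Omega^iY), \]
where $\underline{\Hom}$ denotes morphisms modulo those that factor through a projective, see~\cite{Be}. Hence the spaces $\Hom^*(X,Y)$ in $\Dsg(A)$ have at most countable dimension, and they commute with extension of the field.

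A class $z\in\HH^d(A)$ is a morphism $A\to A[d]$ in the derived category of bimodules. Tensoring with it gives homomorphisms of graded algebras from $\HH^{\ev}(A)$ to $Z^{\ev}(D^b(A))$ and to $Z^{\ev}(\Dsg(A))$. They are compatible with extension of scalars, and $\HH^*(A_K)=\HH^*(A)\otimes_kK$.

\begin{lemma}\label{nil}
Let $z\in\HH^d(A)$, with $d>0$ even. If $z$ is nilpotent on $S$ in $\Dsg(A)$, then $z$ is nilpotent.
\end{lemma}

\begin{proof}
Replace $z$ by a power that vanishes on $S$ in $\Dsg(A)$. In $D^b(A)$, the morphism $z_S$ then factors through a perfect complex $P$. For large $j$ we have $\Hom(P,P[jd])=0$, so $z^j$ vanishes on $P$. By naturality, $z^{j+1}$ vanishes on $S$ in $D^b(A)$.

Now let $z$ act on the derived category of bimodules by tensoring on the right. Then $z^{j+1}$ vanishes on $S\otimes_kS$. The radical filtration shows that $A\in\lev{S\otimes_kS}{\ell(A)}$. So $z$ is nilpotent on the bimodule $A$, and $z_A=z$.
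\end{proof}

\section{Associated Koszul objects}\label{koszul}

In this section and the next, $\T$ is as in Section~\ref{generation}. We fix an object $G$, elements $z_0,\dots,z_n\in Z^d(\T)$ of the same even degree $d$, and a point $t=(t_1,\dots,t_n)\in K^n$.

Put $y_i=z_i-t_iz_0$ for $1\le i\le n$. The \emph{associated Koszul objects} are $G_0=G$ and the objects $G_1,\dots,G_n$ given by triangles
\begin{equation}\label{triangle}
G_{i-1}\xrightarrow{\ y_i\ }G_{i-1}[d]\longrightarrow G_i\xrightarrow{\ \delta_i\ }G_{i-1}[1].
\end{equation}

\begin{lemma}\label{killed}
The elements $y_1,\dots,y_n$ are nilpotent on $G_n$.
\end{lemma}

\begin{proof}
By naturality, the composite of $G_{i-1}[d]\to G_i$ with $(y_i)_{G_i}$ is zero. So $(y_i)_{G_i}$ factors through $\delta_i$. Since $y_i\delta_i=0$, the element $y_i^2$ vanishes on $G_i$. Finally, $G_n$ lies in the thick subcategory generated by $G_i$.
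\end{proof}

The polynomial ring $P=K[Z_0,\dots,Z_n]$ acts on each $\Hom^*(X,Y)$, with $Z_i$ acting as $z_i$. Let $W$ be the multiplicative set of homogeneous polynomials $f$ with $f(1,t_1,\dots,t_n)\neq0$, and define
\[ h(X,Y)=W^{-1}\Hom^*(X,Y). \]
Localization is exact, so $h$ is a cohomological functor in each variable. It is unchanged when either argument is shifted.

Put $x_i=Z_i/Z_0$. Let $\mathcal O$ be the local ring of $K[x]=K[x_1,\dots,x_n]$ at the point $t$. Since $Z_0\in W$, we have
\begin{equation}\label{local}
h(X,Y)=\Hom^*(X,Y)[Z_0^{-1}]\otimes_{K[x]}\mathcal O .
\end{equation}
On this module $z_0$ acts invertibly, and $y_i$ acts as $z_0(x_i-t_i)$.

\section{Generic points}

The module $\End^*(G)$ need not be finitely generated over $P$, and for an arbitrary point $t$ we can say little about $h(G,G)$. The following condition removes this difficulty.

\begin{definition}\label{generic}
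The point $t$ is \emph{generic} for $G$ if there are a subfield $K_0$ of $K$ and a $K$-basis of $\End^*(G)$ such that
\begin{itemize}
\item[(i)] each $z_i$ maps the $K_0$-span of this basis to itself;
\item[(ii)] $t_1,\dots,t_n$ are algebraically independent over $K_0$.
\end{itemize}
\end{definition}

\begin{proposition}\label{exist}
\begin{itemize}
\item[]
\item[(a)] If $K$ is uncountable and $\End^*(G)$ has at most countable dimension, there is a generic point for $G$.
\item[(b)] Let $\T=\Dsg(A_K)$ and $G=S_K$, and suppose that the $z_i$ come from $\HH^d(A)$. If $t_1,\dots,t_n$ are algebraically independent over $k$, then $t$ is generic for $G$.
\end{itemize}
\end{proposition}

\begin{proof}
(a) Choose any basis. The entries of the matrices of $z_0,\dots,z_n$ generate a countable subfield $K_0$, and $K$ has infinite transcendence degree over $K_0$.

(b) Take $K_0=k$, and use $\End^*(S_K)=\End^*(S)\otimes_kK$.
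\end{proof}

\begin{lemma}\label{free}
If $t$ is generic for $G$, then $h(G,G)$ is a free $\mathcal O$-module.
\end{lemma}

\begin{proof}
Let $E_0$ be the $K_0$-span of the basis. By (i), it is a module over $K_0[Z_0,\dots,Z_n]$, and $\End^*(G)=E_0\otimes_{K_0}K$ as $P$-modules. Hence \eqref{local} gives
\[ h(G,G)=E_0[Z_0^{-1}]\otimes_{K_0[x]}\mathcal O. \]
By (ii), no non-zero element of $K_0[x]$ vanishes at $t$. So $\mathcal O$ contains the field $K_0(x)$, and
\[ h(G,G)=\bigl(E_0[Z_0^{-1}]\otimes_{K_0[x]}K_0(x)\bigr)\otimes_{K_0(x)}\mathcal O. \]
The first factor is a vector space over $K_0(x)$, so the tensor product is free over $\mathcal O$.
\end{proof}

\section{Main results}

\subsection{The graded centre}

We keep the notation of Section~\ref{koszul}.

\begin{proposition}\label{key}
Suppose that $f(z_0,\dots,z_n)$ does not vanish on $G$ for any non-zero homogeneous $f\in P$, and that $t$ is generic for $G$. Then $z_0$ is not nilpotent on $G_n$, and $G_n\notin\lev Gn$.
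\end{proposition}

\begin{proof}
Put $E=h(G,G)$ and $E_i=E/(y_1,\dots,y_i)E$. No element of $W$ kills the identity of $G$, so $E\neq0$. By Lemma~\ref{free}, $E$ is free over $\mathcal O$, and $x_1-t_1,\dots,x_n-t_n$ is a regular sequence in $\mathcal O$. Therefore
\begin{equation}\label{regular}
y_i \text{ acts injectively on } E_{i-1} \text{ for } 1\le i\le n,\qquad E_n\ne0.
\end{equation}
Let $\varphi_i:G_i\to G[i]$ be the composite of the appropriate shifts of $\delta_i,\dots,\delta_1$, with $\varphi_0$ the identity of $G$.

\medskip
\noindent\textit{Step 1. We have $h(G,G_i)\cong E_i$, and $\delta_i$ induces the zero map $h(G,G_i)\to h(G,G_{i-1})$.}
Apply $h(G,-)$ to \eqref{triangle}. By induction on $i$ we obtain an exact sequence
\[ E_{i-1}\xrightarrow{\ y_i\ }E_{i-1}\longrightarrow h(G,G_i)\xrightarrow{\ \delta_i\ }E_{i-1}\xrightarrow{\ y_i\ }E_{i-1}. \]
Both claims follow from \eqref{regular}.

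\medskip
\noindent\textit{Step 2. Composition with $\varphi_i$ induces an isomorphism $E_i\cong h(G_i,G)$.}
Apply $h(-,G)$ to \eqref{triangle}. By induction on $i$ we obtain an exact sequence
\[ E_{i-1}\xrightarrow{\ y_i\ }E_{i-1}\longrightarrow h(G_i,G)\longrightarrow E_{i-1}\xrightarrow{\ y_i\ }E_{i-1}, \]
whose second map is composition with $\delta_i$. By \eqref{regular}, this map is surjective with kernel $y_iE_{i-1}$.

\medskip
\noindent\textit{Step 3. Conclusion.}
By Step 2, $h(G_n,G)\neq0$. Since $z_0$ acts invertibly on this module, it is not nilpotent on $G_n$. Moreover $\varphi_n$ is non-zero in $h(G_n,G)$, because composition with $\varphi_n$ maps $E$ onto $h(G_n,G)$.

By Step 1, each of the natural transformations
\[ h(-,G_n)\xrightarrow{\ \delta_n\ }h(-,G_{n-1})\longrightarrow\cdots\xrightarrow{\ \delta_1\ }h(-,G) \]
is zero on all shifts of $G$. Their composite sends the identity of $G_n$ to $\varphi_n\neq 0$. Lemma~\ref{ghost} now gives $G_n\notin\lev Gn$.
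\end{proof}

\begin{theorem}\label{centre}
Let $K$ be an uncountable field and let $\T\neq0$ be a $K$-linear triangulated category. Suppose that $\T=\lev Gm$, where $\End^*(G)$ has at most countable dimension. Then
\[ \trdeg Z^{\ev}(\T)\le m\qquad\text{and}\qquad \trdeg Z^0(\T)\le m-1. \]
\end{theorem}

\begin{proof}
A homogeneous element of $Z^{\ev}(\T)$ that vanishes on $G$ is nilpotent, by Lemma~\ref{ghost}. So if $z_0,\dots,z_n\in Z^d(\T)$ are algebraically independent, no non-zero homogeneous polynomial in them vanishes on $G$. Choose a generic point by Proposition~\ref{exist}(a). Proposition~\ref{key} gives $\T\ne\lev Gn$, so $n+1\le m$. Together with Lemma~\ref{homogeneous}, this proves the first inequality.

For the second, let $z_1,\dots,z_n\in Z^0(\T)$ be algebraically independent and put $z_0=1$. If $f\in P$ is non-zero and homogeneous, then $f(1,z_1,\dots,z_n)$ is not nilpotent. The same argument gives $n+1\le m$.
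\end{proof}

\subsection{The dimension of $\HB(A)$}

\begin{theorem}\label{main}
Let $A$ be a finite dimensional algebra over an algebraically closed field $k$, and let $r=\trdeg\HB(A)$. Then $\Kdim\HB(A)\le r$, and
\begin{itemize}
\item[(a)] $r\le\ell(A)-1$;
\item[(b)] $r\le\repdim A-1$ if $A$ is not semisimple;
\item[(c)] $r\le1$ if $A$ is syzygy-finite;
\item[(d)] $r\le\dim\Dsg(A)+1$ if $k$ is uncountable;
\item[(e)] $r\le2$ if $A$ is tame.
\end{itemize}
\end{theorem}

\begin{proof}
Suppose that $r\ge n+1\geq1$. By Lemma~\ref{homogeneous}, there are classes $z_0,\dots,z_n\in\HH^d(A)$, with $d$ even, whose images in $\HB(A)$ are algebraically independent. We have $d>0$, because $\HH^0(A)$ is finite dimensional.

Let $K$ be an uncountable algebraically closed field containing $k$, and put $\T=\Dsg(A_K)$. The $z_i$ are algebraically independent over $K$ in $\HH^{\ev}(A_K)$. By Lemma~\ref{nil}, applied to $A_K$, no non-zero homogeneous polynomial in them vanishes on $S_K$ in $\T$. So their images in $Z^{\ev}(\T)$ are algebraically independent. By Theorem~\ref{centre} and Section~\ref{singularity},
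\begin{equation}\label{bound}
\T=\lev Gm \text{ for some object } G\quad\Longrightarrow\quad n+1\le m.
\end{equation}

(a) Every object of $\T$ is a shift of a syzygy. A syzygy lies in the radical of a projective module, so its Loewy length is at most $\ell(A)-1$. Hence $\T=\lev{S_K}{\ell(A)-1}$, and \eqref{bound} applies.

(b) Choose a generator and cogenerator $M$ such that $\End_A(M)$ has global dimension $m=\repdim A$. The endomorphism algebra of $M_K$ has the same global dimension. So every $A_K$-module has a resolution by at most $m-1$ modules in $\add M_K$. Hence $\T=\lev{M_K}{m-1}$.

(c) By Lemma~\ref{transfer}(a), there is a module $G$ with $\T=\lev G1$.

(d) Take $K=k$ in \eqref{bound}.

(e) Suppose that $n=2$. Choose $K$ so that it contains elements $t_1,t_2$ algebraically independent over $k$, and take $G=S_K$. By Propositions~\ref{exist}(b) and~\ref{key}, the class $z_0$ is not nilpotent on the Koszul object $G_2$. This object is a shift of a module. So that module has an indecomposable summand $Y$ on which $z_0$ is not nilpotent. By Lemma~\ref{killed}, both $z_1-t_1z_0$ and $z_2-t_2z_0$ are nilpotent on $Y$.

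By Lemma~\ref{transfer}(b), $Y\cong Y'\otimes_{k'}K$ for a field $k'=k(\lambda)$ and an $A_{k'}$-module $Y'$. At least one of $t_1,t_2$ is transcendental over $k'$, say $t_1$. For some $a$ we have $(z_1-t_1z_0)^a=0$ in
\[ \End^*(Y)=\End^*(Y')\otimes_{k'}K. \]
The elements $z_0$ and $z_1$ act through $\End^*(Y')$, and the powers of $t_1$ are linearly independent over $k'$. The coefficient of $t_1^a$ then shows that $z_0^a$ vanishes on $Y$, a contradiction.
\end{proof}

We recall the poset used in~\cite{Re}. Let $A=kQ/I$ with $I$ admissible. Let $\sim$ be the equivalence relation on paths that is compatible with concatenation and is generated by identifying the paths in each minimal relation. The presentation is \emph{homotopy coherent} if every path equivalent to a path in $I$ lies in $I$. In that case $\Sigma$ is the set of classes of paths not in $I$, ordered by $[w]\ge[uwv]$.

\begin{corollary}\label{poset}
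For a homotopy coherent presentation of $A$, the Krull dimension of $\HB(A)$ is at most the dimension of the simplicial complex of chains in $\Sigma$.
\end{corollary}

\begin{proof}
There is a path of length $\ell(A)-1$ that is not in $I$. Its $\ell(A)$ initial subpaths, including the trivial one, have comparable classes in $\Sigma$. These classes are distinct: if $w\sim wv$ with $v$ non-trivial, then $w\sim wv^j\in I$ for large $j$. So $\Sigma$ has a simplex of dimension $\ell(A)-1$, and Theorem~\ref{main}(a) applies.
\end{proof}

\begin{corollary}\label{tensor}
Each of the following graded commutative rings has, modulo nilpotent elements, Krull dimension at most $\ell(A)-1$:
\begin{itemize}
\item[(a)] the cohomology $H^*(B\mathcal C,k)$ of the classifying space of a finite category $\mathcal C$, where $A=k\mathcal C$ is the category algebra;
\item[(b)] the cohomology $\Ext^*(\mathbf 1,\mathbf 1)$ of a finite tensor category whose underlying abelian category is the category of $A$-modules. In particular, this applies to $\Ext^*_A(k,k)$ for a finite dimensional Hopf algebra $A$.
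\end{itemize}
\end{corollary}

\begin{proof}
It suffices to show that each ring is a quotient of $\HH^*(A)$. For (a) this is proved in~\cite{X}.

For (b), take an extension $0\to\mathbf 1\to X_1\to\dots\to X_d\to\mathbf 1\to0$. The tensor product is exact in each variable, so the functors $X_i\otimes-$ form an extension of the identity functor by itself, consisting of exact functors. By the Eilenberg--Watts theorem this is an extension of the bimodule $A$ by itself. Its class in $\HH^d(A)$ acts on $\mathbf 1$ as the given extension. So the ring homomorphism $\HH^*(A)\to\Ext^*(\mathbf 1,\mathbf 1)$ is surjective.
\end{proof}

\subsection{Finite generation}

\begin{theorem}\label{fg}
If $A$ is syzygy-finite, then $\HB(A)$ is a finitely generated algebra of Krull dimension at most one. In particular, this holds for every representation-finite algebra.
\end{theorem}

\begin{proof}
Put $R=\HB(A)$, and let $R^+$ be its part of positive degree. The minimal primes of $R$ are homogeneous. Call one \emph{relevant} if it does not contain $R^+$. Let $\Theta$ be the set of homogeneous elements of $R$ of positive even degree. We use the same letter for an element of $\Theta$ and for a homogeneous lift of it to $\HH^*(A)$.

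\medskip
\noindent\textit{Step 1. There are finitely many relevant primes.}
For $X\in\Dsg(A)$, let $J(X)$ be the set of elements of $\Theta$ that are nilpotent on $X$. It does not depend on the lifts. We have $J(X[1])=J(X)$ and $J(X\oplus Y)=J(X)\cap J(Y)$. Every object of $\Dsg(A)$ is a shift of a module in $\add M$, for a fixed module $M$. Hence only finitely many sets $J(X)$ occur.

For $z\in\Theta$, let $C_z$ be a cone of $z_S$ in $\Dsg(A)$. We claim that, for a relevant prime $\p$,
\begin{equation}\label{detect}
J(C_z)\subseteq\p\quad\Longleftrightarrow\quad z\in\p.
\end{equation}
One implication holds because $z\in J(C_z)$, by Lemma~\ref{killed} and its proof. Conversely, let $z\in\p$. As $R$ is reduced and $\p$ is minimal, $sz=0$ in $R$ for some homogeneous $s\notin\p$. As $\p$ is relevant, we may take $s\in\Theta$. Let $f\in J(C_z)$, and choose $a$ such that $f^a$ vanishes on $C_z$. The triangle defining $C_z$ shows that $f^a=zg$ in $\End^*(S)$, for some $g$. Hence $(sf^a)^b=(sz)^bg^b=0$ in $\End^*(S)$ for large $b$. By Lemma~\ref{nil}, $sf^a=0$ in $R$. So $f\in\p$, which proves \eqref{detect}.

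Let $\p\neq\q$ be relevant primes. Take a homogeneous element of $\p\setminus\q$, multiply it by a homogeneous element of $R^+\setminus\q$, and square the result. This gives $z\in\Theta$ with $z\in\p$ and $z\notin\q$. By \eqref{detect}, $J(C_z)$ is contained in $\p$ but not in $\q$. So a relevant prime is determined by which of the finitely many sets $J(X)$ it contains.

\medskip
\noindent\textit{Step 2. The algebra $R$ is finitely generated.}
If there is no relevant prime, then $R^+=0$ and $R$ is finite dimensional. Otherwise, let $\p$ be a relevant prime. By Theorem~\ref{main}(c), any two elements of $R/\p$ of the same positive degree satisfy a non-trivial homogeneous polynomial relation. This polynomial is a product of linear forms and $R/\p$ is a domain, so the two elements are proportional. Thus each component of $R/\p$ of positive degree has dimension at most one.

By Step 1 and graded prime avoidance, some homogeneous $z\in R^+$ lies in no relevant prime. Multiplication by $z$ is injective on $R/\p$, so it is bijective in all large degrees. Hence $R/\p$ is a finitely generated $k[z]$-module. Since $R$ is reduced, $R^+$ embeds in the product of the finitely many $R/\p$ with $\p$ relevant. Therefore $R^+$, and with it $R$, is a finitely generated $k[z]$-module.
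\end{proof}

\section{Examples}

\begin{example}\label{sharp}
Let $A=k[x_1,\dots,x_c]/(x_1^2,\dots,x_c^2)$ with $c\geq1$, so that $\ell(A)=c+1$. The ring $\HH^*(k[x]/(x^2))$ has a non-nilpotent class of degree two. By the K\"unneth formula, $\HH^*(A)$ contains a polynomial ring in $c$ variables, and $\HB(A)$ is finitely generated of dimension $c$. So equality holds in Theorem~\ref{main}(a). It holds in (b) as well, since $\repdim A\le\ell(A)$ for self-injective algebras~\cite{Au}. For the given presentation, $\Sigma$ is the Boolean lattice of square-free monomials, so equality also holds in Corollary~\ref{poset}. The cases $c=1$ and $c=2$ show that (c) and (e) are sharp.
\end{example}

The remaining examples are triangular matrix algebras $A=\left(\begin{smallmatrix}B&M\\0&C\end{smallmatrix}\right)$. For these there are exact sequences
\begin{equation}\label{happel}
\HH^j(A)\longrightarrow\HH^j(B)\times\HH^j(C)\longrightarrow\Ext^j_{B^{\mathrm{op}}\otimes C}(M,M),
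\end{equation}
see~\cite{GSo,H}. The first map is a ring homomorphism, and the second is the difference of the two actions on $M$. A class in the kernel of the first map vanishes on all simple modules, so it is nilpotent.

\begin{example}
Suppose that $\operatorname{char}k\neq2$, and let $C=k[x,y]/(x^2,y^2)$. Then $\HB(C)=k[u,v]$, where $u$ and $v$ are the classes of degree two attached to the relations $x^2$ and $y^2$. Take $B=k$ and $M=C/(x)$. The class $v$ vanishes on $M$, while $u$ is not nilpotent on $M$. By \eqref{happel},
\[ \HB(A)=k\oplus v\,k[u,v]. \]
This is the phenomenon found in~\cite{Sn,X}. The ring is not finitely generated. It has transcendence degree $2$, and $\ell(A)=3$. So the bound in Theorem~\ref{main}(a) is also attained by an algebra for which finite generation fails. No such algebra has smaller Loewy length, because algebras with radical square zero are syzygy-finite.
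\end{example}

The last example shows that the rings covered by Theorem~\ref{main} include the counterexamples to Hilbert's fourteenth problem, up to passing to the even part.

\begin{example}
Suppose that $\operatorname{char}k=0$. Let $\Lambda$ be the exterior algebra of a vector space $V$, and let $\Gamma\subseteq\mathrm{GL}(V)$ be generated by $g_0=1,g_1,\dots,g_m$. Take $B=C=\Lambda$ and $M=\bigoplus_i\Lambda_{g_i}$, where $\Lambda_g$ is $\Lambda$ with the right action twisted by $g$. By \eqref{happel}, the image of $\HH^*(A)$ is the diagonal copy of $\HH^*(\Lambda)^\Gamma$.

Since $\Lambda$ is Koszul, the image of $\HH^*(\Lambda)$ in $\Ext^*_\Lambda(k,k)=k[V]$ is the graded centre~\cite{BGSS}, which is the even part of $k[V]$. The kernel is nil. This map is equivariant for the reductive group $\mathrm{GL}(V)$, so it has an equivariant linear section on its image. Hence
\[ \HB(A)\cong\bigl(k[V]^\Gamma\bigr)^{\ev}. \]
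For $k=\mathbb C$, choose $\Gamma$ Zariski dense in one of Nagata's unipotent groups~\cite{N}, so that $k[V]^\Gamma$ is not finitely generated. Its even part is not finitely generated either, because its odd part is isomorphic to an ideal of the even part. The noetherian hypothesis of~\cite{BIKO} therefore fails for $A$, but Theorem~\ref{main}(b) still gives $\repdim A\ge1+\trdeg k[V]^\Gamma$.
\end{example}

\end{document}
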